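\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\def\R{{\bf R}}
\def\C{{\bf C}}
\def\bP{{\bf P}}
\def\bE{{\bf E}}
\def\ga{\mathfrak{a}}
\def\gp{\mathfrak{p}}
\def\cC{{\cal C}}
\def\cF{{\cal F}}
\def\cL{{\cal L}}
\def\Tr{{\rm Tr}\,}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\begin{center}
{\bf\Large Noncolliding Brownian motions and\\[1mm]
the Wehrl entropy conjecture\\[2mm] for compact Lie groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.}
We consider an arbitrary irreducible representation of a compact connected Lie group and prove that the coherent states are the only minimizers of the Wehrl entropy. To a given state we attach a Brownian motion on the symmetric space of the complexified group, whose endpoint is reweighted by the state. Its radial part is a noncolliding Brownian motion with drift, with a law that does not depend on the state. The process carries the state to a coherent one, and the mean entropy decreases on the way. This gives an exact formula for the excess entropy and a stability estimate with the optimal universal constant. The argument applies to a class of convex functionals containing the R\'enyi entropies of all positive orders. As a corollary we obtain the sharp reverse H\"older inequality between any two positive exponents for holomorphic sections over a flag manifold.

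\section{Introduction}

Wehrl defined the classical entropy of a quantum state as the entropy of its Husimi function, and conjectured that it is smallest for the Glauber coherent states \cite{W}. Lieb proved this and proposed the same statement for the irreducible representations of $SU(2)$ \cite{L}. After partial results by Schupp \cite{Sc} and Bodmann \cite{Bo}, Lieb's conjecture was proved by Lieb and Solovej \cite{LS1}. They then treated the symmetric representations of $SU(n)$, and conjectured that highest weight states are extremal for a large class of groups and representations \cite{LS2}. In the present paper we prove the entropy conjecture for all irreducible representations of all compact connected Lie groups.

Let $K$ be such a group and $v$ a unit highest weight vector of an irreducible representation $V$. The Husimi function of a density matrix $\sigma$ on $V$ is $Q_\sigma(k)=\la kv,\sigma kv\ra$, $k\in K$, and the Wehrl entropy is
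\begin{equation}\label{eq:S}
S(\sigma)=-\dim V\int_K Q_\sigma\log Q_\sigma\,dk .
\end{equation}
The conjecture says that $S$ is minimized by the projections onto the vectors $kv$. Gnutzmann and \.Zyczkowski \cite{GZ} proposed its analogue for the R\'enyi entropies, that is, for the moments $\int Q_\sigma^p\,dk$, $p>0$. Sugita proved this analogue for all compact semisimple groups when $p=2,3,\dots$ \cite{Su}, but integer moments do not control (\ref{eq:S}). For $SU(2)$, the sharp comparison of any two moments was obtained by Frank \cite{F} and by Kulikov, Nicola, Ortega-Cerd\`a and Tilli \cite{KNOT}, using the isoperimetric inequality on the sphere. Stability was proved by Garc\'{\i}a-Ferrero and Ortega-Cerd\`a for $SU(2)$ \cite{GO}, and by Nicola, Riccardi and Tilli for the symmetric representations of $SU(n)$ \cite{NRT}. To our knowledge the entropy conjecture has remained open in general, and already for the family of exterior powers of $\C^n$, whose coherent states are the Slater determinants.

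Our method comes from the paper of Katori and Tanemura on the Harish-Chandra formula \cite{KT}. They changed the law of the endpoint of a matrix-valued Brownian motion. By unitary invariance, the process of eigenvalues feels this change only through the eigenvalues of the endpoint. A generalized Imhof relation then identifies it as a system of noncolliding Brownian motions, and an integral over the group is read off from the identification. We apply this scheme to the Brownian motion on $G/K$, where $G$ is the complexification of $K$, with a weight on the endpoint made from $\sigma$. The radial part turns out to have the same law for all $\sigma$. It moves away from all walls of the Weyl chamber, and this forces the evolving state to become coherent. Integrals over $K$ such as $-S$ are submartingales along the process.

In this way we show that coherent states maximize $\int\Phi(Q_\sigma)\,dk$ whenever $x^2\Phi''(x)$ is nonnegative and nondecreasing, and that the same holds when $Q_\sigma$ is replaced by any normalized positive power of it (Theorem \ref{thm:main}). The sharp comparison of any two moments follows (Corollary \ref{cor:moments}). For the entropy we obtain an exact formula for the excess over the minimum, together with explicit lower bounds (Theorem \ref{thm:entropy}).

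The process used for the entropy is known in physics as continuous isotropic measurement. Its convergence to the coherent state measurement was studied by Shojaee et al.\ \cite{SJ} and by Jackson and Caves \cite{JC}. Writing an entropy as the time integral of a squared drift is an idea of F\"ollmer, applied to functional inequalities by Lehec \cite{Le}. The integrand in our formula is the excess of the invariant uncertainty of Delbourgo and Fox \cite{DF}.

For the representations they treat, the theorems of \cite{LS1,LS2,F,KNOT} allow every convex $\Phi$. We do not prove that stronger statement for general $K$. The monotonicity of $x^2\Phi''(x)$ is used at one place, in (\ref{eq:gradB}).

\section{Preliminaries and Statement of Results}

\subsection{Coherent states}

The center of $K$ acts on $V$ by scalars, so we may assume that $K$ is semisimple and simply connected. Let $dk$ be its Haar probability measure, $\mathfrak{k}$ its Lie algebra and $G$ its complexification. We fix a $K$-invariant inner product on $\gp=\sqrt{-1}\,\mathfrak{k}$, an orthonormal basis $\{X_j\}$ of $\gp$, and a maximal abelian subspace $\ga\subset\gp$, which is identified with its dual. Let $\ga_+$ be an open Weyl chamber, $W$ the Weyl group and $\rho$ half the sum of the positive roots, each counted once. We put
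$$
h(x)=\prod_{\alpha>0}\la\alpha,x\ra,\qquad
D_y(x)=\sum_{w\in W}{\rm sgn}(w)\,e^{2\la wy,x\ra},\qquad x,y\in\ga .
$$

Let $V$ be the irreducible unitary representation with highest weight $\lambda\ne0$, extended holomorphically to $G$, and let $v$ be a unit highest weight vector. Every weight $\omega$ satisfies $|\omega|\le|\lambda|$, with equality only for $\omega\in W\lambda$. Hence $X\in\gp$ acts as a Hermitian operator of norm at most $|\lambda||X|$. The Casimir operator $\sum_jX_j^2$ acts as the scalar $\la\lambda,\lambda+2\rho\ra$.

A {\it state} is a nonnegative operator on $V$ of trace one. It is {\it coherent} if it equals $k\sigma_0k^{-1}$ for some $k\in K$, where $\sigma_0$ is the orthogonal projection onto $\C v$. For a nonnegative operator $\sigma$, $g\in G$ and $p>0$ we set
$$
Q_\sigma(g)=\la gv,\sigma gv\ra,\qquad
M_p(\sigma)=d(p)\int_KQ_\sigma(k)^p\,dk,\qquad
d(p)=\frac{h(p\lambda+\rho)}{h(\rho)} .
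$$
Weyl's dimension formula and Schur's lemma give
\begin{equation}\label{eq:M12}
d(1)=\dim V,\qquad M_1(\sigma)=\Tr\sigma,\qquad M_2(\sigma)=\Tr[\Pi(\sigma\otimes\sigma)],
\end{equation}
where $\Pi$ projects $V\otimes V$ onto its component of highest weight $2\lambda$. If $\sigma\neq0$, the real analytic function $Q_\sigma$ is positive almost everywhere on $K$. For a state $\sigma$ we define $\mu(\sigma)\in\gp$ and $\delta(\sigma)\ge0$ by
$$
\la\mu(\sigma),X\ra=\Tr(\sigma X),\quad X\in\gp,\qquad
\delta(\sigma)=|\lambda|^2-|\mu(\sigma)|^2 .
$$

\subsection{Matrix-valued processes and noncolliding Brownian motions}

Functions on $G/K$ are regarded as right $K$-invariant functions on $G$. Their gradient and Laplacian are given by
$$
\la\nabla f(g),X\ra=\frac{d}{dt}f(ge^{tX})\Big|_{t=0},\qquad
\Delta f(g)=\sum_j\frac{d^2}{dt^2}f(ge^{tX_j})\Big|_{t=0}.
$$
Each point of $G/K$ can be written as $ke^HK$, and each point of $\gp$ as ${\rm Ad}(k)H$, with a unique $H\in\overline{\ga_+}$ called its radial part. Let $g(t)K$, $t\ge0$, be the Brownian motion on $G/K$ with generator $\Delta/2$, started from the coset of the identity $e$. We denote its law by $\bP$ and its radial part by $H(t)$. For $K=SU(n)$ it is the process $g(t)g(t)^*$ of positive definite matrices, and $2H(t)$ lists the logarithms of the eigenvalues.

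We write the Iwasawa decomposition as $g={\rm k}(g)e^{I(g)}{\rm n}(g)$, with $I(g)\in\ga$, so that
\begin{equation}\label{eq:gv}
gv=e^{\la\lambda,I(g)\ra}\,{\rm k}(g)v ,
\end{equation}
and we put $b(g,k)=-I(g^{-1}k)$. The following facts are classical. For (i)--(iii) see Chapters I, II and IV of \cite{H}, noting that every root of $G/K$ has multiplicity two. Item (iv) is the heat kernel formula of \cite{G} in polar coordinates, and (v) is the Harish-Chandra formula \cite{HC}.

\begin{prop}\label{prop:known}
{\rm (i)} For a bounded measurable function $f$ on $K$ and $g\in G$,
$$\int_Kf({\rm k}(gk))\,dk=\int_Kf(k)\,e^{4\la\rho,b(g,k)\ra}dk .$$
{\rm (ii)} For $f\in C^2(\ga)$ and $k\in K$, with $\Delta_{\ga}$ and $\nabla_{\ga}$ the Euclidean operators,
$$\Delta\big[f(b(\cdot,k))\big]=\big(\Delta_{\ga}f-4\la\rho,\nabla_{\ga}f\ra\big)(b(\cdot,k)).$$
{\rm (iii)} For $q>0$ and $H\in\ga_+$,
$$\Psi_q(H):=\int_K\|e^Hkv\|^{2q}dk=\frac{D_{q\lambda+\rho}(H)}{d(q)\,D_\rho(H)} .$$
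{\rm (iv)} Under $\bP$, the density of $H(t)$ on $\ga_+$ is proportional to $h(H)D_\rho(H)e^{-|H|^2/2t}$.

\noindent{\rm (v)} For $x,y\in\ga_+$, the integral $\int_Ke^{2\la{\rm Ad}(k)x,y\ra}dk$ is a constant multiple of $D_y(x)/(h(x)h(y))$.
\end{prop}

Let $\Xi(t)$ be the standard Brownian motion in the Euclidean space $\gp$, and let $\nu\in\ga_+$. The Lebesgue measure of $\gp$ has radial density proportional to $h^2$. By (v), the radial part of $\Xi(t)+2t\nu$ therefore has density proportional to
\begin{equation}\label{eq:ncbm}
h(H)\,D_\nu(H)\,e^{-|H|^2/2t},\qquad H\in\ga_+ .
\end{equation}
This is the distribution at time $t$ of the {\it noncolliding Brownian motion with drift $2\nu$}, that is, of the Brownian motion in $\ga$ with this drift, started from the origin and conditioned to stay in the chamber (see \cite{BBO}).

Now fix $q>0$ and a state $\sigma$, and put
$$
Z(g)=M_q(g^*\sigma g),\qquad
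a=2q|\lambda|,\qquad \beta=8q\la\lambda,\rho\ra,\qquad \kappa=a^2+\beta .
$$
On the paths up to time $T$ we change the law of the endpoint by setting
\begin{equation}\label{eq:tilt}
d\bP^{\sigma,q}=e^{-\kappa T/2}\,\frac{Z(g(T))}{Z(e)}\,d\bP .
\end{equation}
We check in Section 3.1 that these are probability measures, consistent in $T$. Expectation with respect to them is denoted by $\bE^{\sigma,q}$. Finally we set
$$
\sigma_g=\frac{g^*\sigma g}{\Tr(g^*\sigma g)},\qquad \sigma(t)=\sigma_{g(t)} .
$$
The state $\sigma(t)$ is defined up to conjugation by $K$, and only conjugation invariant functions of it will appear.

\subsection{Results}

Let $\cC$ be the class of continuous functions $\Phi:[0,\infty)\to\R$, of class $C^2$ on $(0,\infty)$, for which $x^2\Phi''(x)$ is nonnegative and nondecreasing. It contains $x\log x$, the powers $x^p$ with $p>1$, the functions $-x^p$ with $0<p<1$, and $\max(x-c,0)^3$ with $c>0$.

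\begin{thm}\label{thm:main}
Let $q>0$ and $\Phi\in\cC$. Then $M_q(\sigma_0)=1$, and every state $\sigma$ satisfies
\begin{equation}\label{eq:main}
\int_K\Phi\left(\frac{Q_\sigma(k)^q}{M_q(\sigma)}\right)dk\le\int_K\Phi\big(Q_{\sigma_0}(k)^q\big)\,dk .
\end{equation}
If $\Phi''>0$ on $(0,\infty)$, equality holds if and only if $\sigma$ is coherent.
\end{thm}

\begin{cor}\label{cor:moments}
For $0<q<p<\infty$ and every state $\sigma$,
$$M_p(\sigma)^{1/p}\le M_q(\sigma)^{1/q},$$
with equality if and only if $\sigma$ is coherent. In particular, for every $p>0$, $p\neq1$, the coherent states are the only minimizers of the R\'enyi--Wehrl entropy $(1-p)^{-1}\log(\dim V\int_KQ_\sigma^p\,dk)$.
\end{cor}

For the entropy (\ref{eq:S}) more can be said. Let $\gamma$ be the smallest nonzero value of $|\lambda|^2-\la\omega,\omega'\ra$, where $\omega$ and $\omega'$ run over the weights of $V$. Note that $\gamma>0$.

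\begin{thm}\label{thm:entropy}
Every state $\sigma$ satisfies
\begin{equation}\label{eq:formula}
S(\sigma)=\sum_{\alpha>0}\frac{\la\lambda,\alpha\ra}{\la\lambda+\rho,\alpha\ra}
+2\,\bE^{\sigma,1}\int_0^\infty\delta(\sigma(t))\,dt ,
\end{equation}
and the sum over the roots equals $S(\sigma_0)$. Moreover,
\begin{equation}\label{eq:stab}
S(\sigma)-S(\sigma_0)\ \ge\ \frac12\big(1-M_2(\sigma)\big)
\ \ge\ \frac{\gamma}{4\la\lambda,\lambda+\rho\ra}\Big(1-\max_KQ_\sigma\Big).
\end{equation}
Thus the minimizers of $S$ are exactly the coherent states. The constant $1/2$ cannot be replaced by a larger one valid for all $K$ and $\lambda$.
\end{thm}

\noindent{\bf Remark}\quad
For the exterior powers of $\C^n$ the minimizers are the Slater determinants, and for the half-spin representations they are the pure fermionic Gaussian states of a given parity. For a nonzero homogeneous polynomial $f$ of degree $m\geq1$ on $\C^n$, Corollary \ref{cor:moments} says that
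$$
p\mapsto\left\{\binom{pm+n-1}{n-1}\int_{|z|=1}|f(z)|^{2p}\,dz\right\}^{1/p},
$$
with $dz$ the uniform probability measure, is strictly decreasing on $(0,\infty)$ unless $f$ is a power of a linear form. The theorem of \cite{LS2} compares the value at $p$ with the value at $1$, while \cite{F,KNOT} give the monotonicity for $n=2$.

\section{Proofs}

\subsection{Proof of Theorem \ref{thm:main}}

Fix $q$, $\sigma$ and $\Phi$, and put
$$
\varphi(y)=\Phi(e^y),\qquad \eta=\varphi'-\varphi .
$$
Then $\eta'(y)=e^{2y}\Phi''(e^y)$, so that $\eta$ is nondecreasing and convex. By convexity of $\Phi$ we have $\Phi(x)-\Phi(0)\le x\Phi'(x)\le\Phi(2x)-\Phi(x)$, and so $\varphi'(y)\to0$ as $y\to-\infty$. Hence $\varphi$, $\varphi'$ and $\varphi''$ are bounded on every half-line $(-\infty,c]$, and $\eta$ has a finite limit at $-\infty$. For $g\in G$ and $s\in\R$ we define
\begin{align*}
A(g,s)&=\int_K\varphi\big(q\log Q_\sigma(gk)-s\big)\,dk,\\
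B(g,s)&=\int_K\eta\big(q\log Q_\sigma(gk)-s\big)\,dk=-(A_s+A),\\
C(g,s)&=\int_K\eta'\big(q\log Q_\sigma(gk)-s\big)\,dk=-B_s=A_{ss}+A_s\ \ge0 .
\end{align*}
Subscripts $s$ denote partial derivatives. The operators $\nabla$ and $\Delta$ act on $A$ and $B$ with $s$ held fixed. We first show that $A$ solves a damped wave equation.

\begin{lem}\label{lem:wave}
The functions $A$ and $Z$ are of class $C^2$, and
$$\Delta A=a^2A_{ss}-\beta A_s,\qquad \Delta Z=\kappa Z .$$
\end{lem}

\begin{proof}
If $k'={\rm k}(gk)$, then $I(gk)=b(g,k')$, and (\ref{eq:gv}) gives $Q_\sigma(gk)=e^{2\la\lambda,b(g,k')\ra}Q_\sigma(k')$. By Proposition \ref{prop:known} (i),
$$
A(g,s)=\int_K\varphi\big(q\log Q_\sigma(k)-s+2q\la\lambda,b(g,k)\ra\big)\,e^{4\la\rho,b(g,k)\ra}\,dk .
$$
The function $b$ is smooth, and $\log Q_\sigma$ is bounded above and finite almost everywhere on $K$. The bounds on $\varphi,\varphi',\varphi''$ therefore allow us to differentiate twice under the integral sign. For $f(x)=\varphi(c+2q\la\lambda,x\ra)e^{4\la\rho,x\ra}$ we compute
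$$
\Delta_{\ga}f-4\la\rho,\nabla_{\ga}f\ra=(a^2\varphi''+\beta\varphi')\,e^{4\la\rho,x\ra}.
$$
The first equation now follows from Proposition \ref{prop:known} (ii). The second is the case $\varphi(y)=d(q)e^y$, in which $A=Ze^{-s}$.
\end{proof}

The next lemma is a form of Hardy's convexity theorem for means of subharmonic functions.

\begin{lem}\label{lem:speed}
For a unit vector $X\in\gp$, the function $t\mapsto B(ge^{tX},s+at)$ is convex and nonincreasing on $\R$. The same holds for $t\mapsto e^{-at}Z(ge^{tX})$.
\end{lem}

\begin{proof}
For $\zeta\in\C$ we have
$$
q\log Q_\sigma(ge^{\zeta X}k)-a\,{\rm Re}\,\zeta
=2q\log\big\|\sigma^{1/2}g\,e^{\zeta(X-|\lambda|)}kv\big\| .
$$
The right side is subharmonic in $\zeta$, or identically $-\infty$. It is bounded above on ${\rm Re}\,\zeta\ge0$, uniformly in $k$, because $X\le|\lambda|$ on $V$. Since $\eta$ is convex and nondecreasing, $B(ge^{\zeta X},s+a\,{\rm Re}\,\zeta)$ is a continuous subharmonic function, bounded above on that half-plane. It does not depend on ${\rm Im}\,\zeta$, since $e^{\sqrt{-1}\,\theta X}\in K$ for real $\theta$. So it is a convex function of ${\rm Re}\,\zeta$ which is bounded above on $[0,\infty)$, and such a function is nonincreasing. The choice $\eta(y)=d(q)e^y$ gives the statement for $Z$.
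\end{proof}

Put $\ell=\log Z$. Differentiating at $t=0$ in Lemma \ref{lem:speed}, for all unit vectors $X$, we obtain
\begin{equation}\label{eq:gradB}
|\nabla B|\le aC,\qquad |\nabla\ell|\le a .
\end{equation}
By Lemma \ref{lem:wave}, $e^{-\kappa t/2}Z(g(t))$ is a positive local martingale under $\bP$. Since $\nabla\ell$ is bounded, Novikov's criterion shows that it is a martingale. Thus (\ref{eq:tilt}) defines a conservative diffusion on $G/K$, whose generator is $\cL/2$ with
$$
\cL f=\Delta f+2\la\nabla\ell,\nabla f\ra .
$$
Its radial part is identified by the invariance argument of \cite{KT}. Relation (\ref{eq:Imhof}) below plays the role of their generalized Imhof relation.

\begin{lem}\label{lem:Imhof}
For the radial paths up to time $T$,
\begin{equation}\label{eq:Imhof}
\bP^{\sigma,q}(H(\cdot)\in dw)=e^{-\kappa T/2}\,\Psi_q(w(T))\,\bP(H(\cdot)\in dw),
\end{equation}
whatever the state $\sigma$ is. Moreover $M_q(\sigma_0)=1$, and for every continuous function $\cF$ on the set of states which is invariant under conjugation by $K$,
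\begin{equation}\label{eq:limit}
\lim_{t\to\infty}\bE^{\sigma,q}\,\cF(\sigma(t))=\cF(\sigma_0).
\end{equation}
\end{lem}

\begin{proof}
By (\ref{eq:gv}), $\int_KQ_\sigma(kg)^q\,dk=\|gv\|^{2q}\int_KQ_\sigma(k)^q\,dk$ for all $g\in G$. Taking $g=e^Hk'$ and integrating over $k'$, we find
\begin{equation}\label{eq:mean}
\int_KZ(ke^H)\,dk=Z(e)\Psi_q(H).
\end{equation}
Left multiplication of the whole path by an element of $K$ preserves $\bP$ and does not change the radial path. For events depending on the radial path, the weight in (\ref{eq:tilt}) may therefore be replaced by its average over $K$. With (\ref{eq:mean}) this proves (\ref{eq:Imhof}).

By (\ref{eq:Imhof}) and Proposition \ref{prop:known} (iii), (iv), the law of $H(t)$ under $\bP^{\sigma,q}$ is (\ref{eq:ncbm}) with $\nu=q\lambda+\rho\in\ga_+$. Since $(\Xi(t)+2t\nu)/t\to2\nu$, we conclude that $H(t)/t\to2\nu$ in probability. Let us write $H\to\infty$ when $\la\alpha,H\ra\to\infty$ for every $\alpha>0$. Then $H(t)\to\infty$ in probability.

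As $H\to\infty$, the contractions $e^{H-\la\lambda,H\ra}$ on $V$ converge to $\sigma_0$. Hence $e^{-2q\la\lambda,H\ra}\Psi_q(H)\to\int_KQ_{\sigma_0}^q\,dk$. By Proposition \ref{prop:known} (iii) this limit is $1/d(q)$, which proves $M_q(\sigma_0)=1$. We also have
$$
e^{-2\la\lambda,H\ra}\,e^Hk^{-1}\sigma k\,e^H\to Q_\sigma(k)\,\sigma_0 .
$$
So $e^{-2q\la\lambda,H\ra}Z(ke^H)\to Q_\sigma(k)^q$ boundedly, and $\sigma_{ke^H}\to\sigma_0$ for almost every $k$. By dominated convergence,
$$
\bE^{\sigma,q}\big[\cF(\sigma(t))\,\big|\,H(t)=H\big]
=\frac{\int_K\cF(\sigma_{ke^H})Z(ke^H)\,dk}{\int_KZ(ke^H)\,dk}\to\cF(\sigma_0)
$$
as $H\to\infty$. The quotient is bounded and does not depend on $t$, so (\ref{eq:limit}) follows.
\end{proof}

Let $\cF(\sigma)$ be the left side of (\ref{eq:main}). It is a continuous, conjugation invariant function on the compact set of states. Put
$$
F(g)=\cF(\sigma_g)=A(g,\ell(g)).
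$$
From now on $A$, $B$, $C$ and their partial derivatives are evaluated at $(g,\ell(g))$. By the chain rule,
\begin{align*}
\nabla F&=\nabla A+A_s\nabla\ell,\\
\Delta F&=\Delta A+2\la\nabla A_s,\nabla\ell\ra+A_{ss}|\nabla\ell|^2+A_s\Delta\ell .
\end{align*}
Lemma \ref{lem:wave} gives $\Delta A=a^2A_{ss}-\beta A_s$ and $\Delta\ell=a^2+\beta-|\nabla\ell|^2$. The terms containing $\beta$ cancel, and we arrive at
\begin{align}
\cL F&=(a^2+|\nabla\ell|^2)(A_{ss}+A_s)+2\la\nabla\ell,\nabla(A_s+A)\ra\nonumber\\
&=(a^2+|\nabla\ell|^2)\,C-2\la\nabla\ell,\nabla B\ra .\label{eq:LF}
\end{align}
By (\ref{eq:gradB}),
\begin{equation}\label{eq:sub}
\cL F\ge(a-|\nabla\ell|)^2\,C\ge0 .
\end{equation}
We apply It\^o's formula to $F(g(t))$, stopped on leaving a large ball. The stopping can be removed, since $F$ is bounded and $\cL F\ge0$. Letting $t\to\infty$ and using (\ref{eq:limit}), we obtain
\begin{equation}\label{eq:Dynkin}
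\cF(\sigma_0)-\cF(\sigma)=\frac12\,\bE^{\sigma,q}\int_0^\infty\cL F(g(t))\,dt\ \ge0 .
\end{equation}
This is (\ref{eq:main}).

Coherent states give equality by invariance. Conversely, suppose that $\Phi''>0$ and that equality holds. Then $C>0$. Since $\cL F(g(t))$ is continuous and nonnegative, (\ref{eq:Dynkin}) forces $\cL F(e)=0$, and so $|\nabla\ell(e)|=a$ by (\ref{eq:sub}). Let $X=\nabla\ell(e)/a$. The function $e^{-at}Z(e^{tX})$ is convex and nonincreasing, and its derivative vanishes at $t=0$. Hence it is constant on $[0,\infty)$. This means that the continuous subharmonic functions
$$
f_k(\zeta)=\big\|\sigma^{1/2}e^{\zeta(X-|\lambda|)}kv\big\|^{2q},\qquad k\in K,
$$
have a constant average over $k$ on ${\rm Re}\,\zeta\geq0$. They depend continuously on $k$, so each of them has the mean value property in this half-plane.

The function $f_k^{1/2}$ is also subharmonic. If ${\rm m}$ denotes the mean over a circle with center $\zeta$ in the half-plane, then
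$$
f_k(\zeta)^{1/2}\le{\rm m}(f_k^{1/2})\le{\rm m}(f_k)^{1/2}=f_k(\zeta)^{1/2}.
$$
Equality in the Schwarz inequality shows that $f_k$ equals $f_k(\zeta)$ on every such circle. So $f_k$ is constant on the half-plane. Integrating $f_k(t)^{1/q}=f_k(0)^{1/q}$ over $k$ and using (\ref{eq:M12}), we get
$$
\Tr\big(\sigma e^{2t(X-|\lambda|)}\big)=1,\qquad t\ge0 .
$$
Thus $\sigma$ is supported in the kernel of $X-|\lambda|$. After a conjugation we may assume $X\in\overline{\ga_+}$. A weight $\omega$ with $\la\omega,X\ra=|\lambda|$ must equal $|\lambda|X$. It is then dominant and of length $|\lambda|$, so $\omega=\lambda$. Hence the kernel is $\C v$, and $\sigma$ is coherent. \qed

\subsection{Proof of Corollary \ref{cor:moments}}

Take $\Phi(x)=x^{p/q}$ in Theorem \ref{thm:main}. Since $M_p(\sigma_0)=1$, inequality (\ref{eq:main}) becomes $M_p(\sigma)\le M_q(\sigma)^{p/q}$, with equality only for coherent states. As $M_1(\sigma)=1$, a state which is not coherent has $M_p(\sigma)<1$ for $p>1$ and $M_p(\sigma)>1$ for $0<p<1$. This is the assertion on the R\'enyi--Wehrl entropies. \qed

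\subsection{Proof of Theorem \ref{thm:entropy}}

Differentiating $\int_KQ_{\sigma_0}^p\,dk=1/d(p)$ at $p=1$ gives $S(\sigma_0)=d'(1)/d(1)$, which is the sum in (\ref{eq:formula}).

We use Section 3.1 with $q=1$, and write $\mu=\mu(\sigma_g)$ and $\delta=\delta(\sigma_g)$. Now $Z(g)=\Tr(g^*\sigma g)$, so that
$$
\nabla\ell=2\mu,\qquad a^2-|\nabla\ell|^2=4\delta .
$$
First let $\Phi(x)=d(1)\,x\log x$, for which $\cF=-S$. Then $B(g,s)=Z(g)e^{-s}$, and at $s=\ell(g)$ we have $C=1$ and $\nabla B=\nabla\ell$. By (\ref{eq:LF}), $\cL F=4\delta$, and (\ref{eq:Dynkin}) becomes (\ref{eq:formula}).

Next let $\Phi(x)=d(2)\,x^2$, and denote the corresponding function $F$ by $R(g)=M_2(\sigma_g)$. In this case $B=A$, $C=2R$ and $\nabla B=\nabla R+2R\nabla\ell$. By (\ref{eq:LF}),
\begin{equation}\label{eq:LR}
\cL R=8R\delta-4\la\mu,\nabla R\ra .
\end{equation}
From (\ref{eq:M12}) we have $1-R=\Tr[(1-\Pi)(\sigma_g\otimes\sigma_g)]$. For $X\in\gp$, the operator $X^{(2)}=X\otimes1+1\otimes X$ commutes with $\Pi$ and is at most $2|\lambda||X|$. Hence
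\begin{align*}
-\la X,\nabla R\ra
&=2\,\Tr\big[(1-\Pi)\big(X^{(2)}-2\la\mu,X\ra\big)(\sigma_g\otimes\sigma_g)\big]\\
&\le4(1-R)\big(|\lambda||X|-\la\mu,X\ra\big).
\end{align*}
We take $X=\mu$ and use $2|\mu|(|\lambda|-|\mu|)\le\delta$. This gives $-\la\mu,\nabla R\ra\le2(1-R)\delta$, and so $\cL R\le8\delta$ by (\ref{eq:LR}). The measure $\bP^{\sigma,1}$ does not depend on $\Phi$. Therefore (\ref{eq:Dynkin}) and (\ref{eq:formula}) yield
$$
1-M_2(\sigma)\le4\,\bE^{\sigma,1}\int_0^\infty\delta(\sigma(t))\,dt=2\big(S(\sigma)-S(\sigma_0)\big),
$$
which is the first inequality in (\ref{eq:stab}).

For the second, let $\Omega=\sum_jX_j\otimes X_j$. On a component of $V\otimes V$ with highest weight $\tau$, it acts as $\frac12\la\tau,\tau+2\rho\ra-\la\lambda,\lambda+2\rho\ra$. This number equals $|\lambda|^2$ for $\tau=2\lambda$, and is always at least $-\la\lambda,\lambda+2\rho\ra$. Thus
\begin{equation}\label{eq:d1}
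\delta(\sigma)=\Tr\big[(|\lambda|^2-\Omega)(\sigma\otimes\sigma)\big]
\le2\la\lambda,\lambda+\rho\ra\big(1-M_2(\sigma)\big).
\end{equation}
After a conjugation we may assume $\mu(\sigma)\in\ga$. Then $\mu(\sigma)=\sum_\omega p_\omega\,\omega$, where $p_\omega$ is the trace of $\sigma$ over the weight space of $\omega$. The weight space of $\omega\in W\lambda$ is spanned by a vector $kv$, so $p_\omega\le\max_KQ_\sigma$ for these weights. The nonnegative number $|\lambda|^2-\la\omega,\omega'\ra$ vanishes only when $\omega=\omega'\in W\lambda$. Consequently
\begin{align}
\delta(\sigma)&=\sum_{\omega,\omega'}p_\omega p_{\omega'}\big(|\lambda|^2-\la\omega,\omega'\ra\big)\nonumber\\
&\ge\gamma\Big(1-\sum_{\omega\in W\lambda}p_\omega^2\Big)\ge\gamma\Big(1-\max_KQ_\sigma\Big).\label{eq:d2}
\end{align}
Inequalities (\ref{eq:d1}) and (\ref{eq:d2}) give the rest of (\ref{eq:stab}). Note that $\max_KQ_\sigma=1$ only for coherent states.

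It remains to show that $1/2$ is optimal. Let $SO(n)$, $n\ge5$, act on $\C^n$, with $v=(e_1+\sqrt{-1}\,e_2)/\sqrt2$, and let $\sigma$ be the projection onto a real unit vector. Then $2Q_\sigma$ is the sum of the squares of two coordinates of a uniform point on the unit sphere of $\R^n$. It has the beta distribution with parameters $1$ and $n/2-1$. Weyl's formula gives
$$
d(p)=\frac{(2p+n-2)\,\Gamma(p+n-2)}{\Gamma(p+1)\,\Gamma(n-1)},
$$
and so
$$
M_p(\sigma)=\frac{(2p+n-2)\,\Gamma(p+n-2)\,\Gamma(n/2)}{2^p\,\Gamma(n-1)\,\Gamma(p+n/2)} .
$$
Hence $1-M_2(\sigma)=1/n$. With $\psi=\Gamma'/\Gamma$ we also have
\begin{align*}
S(\sigma)-S(\sigma_0)&=-\frac{d}{dp}\log M_p(\sigma)\Big|_{p=1}\\
&=\log2+\psi\Big(\frac n2+1\Big)-\psi(n-1)-\frac2n=\frac1{2n}+O(n^{-2}).
\end{align*}
The ratio of $S(\sigma)-S(\sigma_0)$ to $1-M_2(\sigma)$ thus tends to $1/2$ as $n\to\infty$. \qed

\end{document}
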